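# The G-closure of any number of isotropic conductors in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all effective tensors of planar composites made of $N$ isotropic conductors in prescribed proportions, for every $N$, all positive conductivities and all volume fractions. Each is a limit of laminates with two orthogonal layering directions, and the set is described exactly by a scalar obstacle problem in two variables. For three phases we obtain the optimal isotropic bounds explicitly, in terms of an elliptic integral. The main tool is a new Lipschitz truncation theorem for planar maps.

## 1. Introduction

Fix $0<\sigma_1<\dots<\sigma_N<\infty$ and a probability vector $m$. A *composite* is a measurable function $\sigma$ on $\mathbb T=\mathbb R^2/\mathbb Z^2$ that equals $\sigma_i$ on a set of area $m_i$. Its effective tensor is the symmetric matrix $A$ with
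$$v\cdot Av=\min_{u\in H^1(\mathbb T)}\int_{\mathbb T}\sigma|v+\nabla u|^2 .$$
The *G-closure problem* asks for the closure $\mathcal G(m)$ of the set of these tensors.

Liu, James and Leo [13] introduced E-inclusions as structures that attain the Hashin–Shtrikman bounds [10], and asked for which parameters they exist. With three or more phases these bounds are often unattainable. The underlying question is what the optimal bounds and structures then are. We answer it for planar conductivity.

### Previous results

* For $N=2$, $\mathcal G(m)$ was found by Lurie and Cherkaev [14] and by Murat and Tartar [18].
* For $N\ge3$, the Hashin–Shtrikman bounds and their anisotropic versions are attained in restricted ranges of $m$. See Milton [15], Gibiansky and Sigmund [9], Albin, Cherkaev and Nesi [2], and Liu [12]. Nesi [16] proved stronger bounds outside those ranges.
* For $N=3$ and $\sigma_3=\infty$, Cherkaev [6] found the optimal isotropic bound, and Cherkaev and Zhang [8] studied the anisotropic case. The paper [6] also proposes formulas for finite $\sigma_3$, based on pointwise restrictions on optimal fields; we do not use them. The recent work of Cherkaev and Gibiansky [7] again treats $\sigma_3=\infty$.
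* Laminates do not suffice in general. Bogdan [4] gives a planar counterexample with two phases and two coupled potentials.

To my knowledge, $\mathcal G(m)$ had not been determined for any $N\ge3$, and it was not known whether laminates generate it.

### New results

Let $\mathcal L$ be the smallest closed set of triples $(k_1,k_2,m)$ that contains the pure phases $(\sigma_i,\sigma_i,e_i)$ and is convex both in the variables $(1/k_1,k_2,m)$ and in the variables $(k_1,1/k_2,m)$. It describes the limits of laminates layered in the two coordinate directions.

For $\gamma\in\mathbb R^N$ put
$$W_i(x,y)=\sigma_i(x^2+y^2)+\gamma_i,\qquad W=\min_iW_i .$$
Let $\Phi=\Phi_{\sigma,\gamma}$ be the largest function below $W$ on $\mathbb R^2$ that is convex in $x$ and in $y$ separately.

**Theorem 1.** *Let $A$ be symmetric with eigenvalues $k_1,k_2>0$. The following are equivalent.*

1. *$A\in\mathcal G(m)$.*
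2. *$(k_1,k_2,m)\in\mathcal L$.*
3. *For all $\gamma\in\mathbb R^N$ and $x,y\ge0$,*
$$k_1x^2+k_2y^2+\gamma\cdot m\ge\Phi_{\sigma,\gamma}(x,y),\qquad \frac{x^2}{k_1}+\frac{y^2}{k_2}+\gamma\cdot m\ge\Phi_{1/\sigma,\gamma}(x,y).$$

*The isotropic conductivities in $\mathcal G(m)$ form the interval $[k_-(\sigma,m),\,1/k_-(1/\sigma,m)]$, where*
$$k_-(\sigma,m)=\tfrac12\sup_\gamma\big(\Phi_{\sigma,\gamma}(1,1)-\gamma\cdot m\big).$$

For $N=3$ we evaluate $k_-$. For $\sigma_1\le\tau<\sigma_2$ and $0\le s\le\tau$ define
$$\theta=\frac{\sigma_3-\sigma_2}{2}\int_s^\tau\frac{dr}{\sqrt{(\sigma_2^2-r^2)(\sigma_3^2-r^2)}},\qquad u_\pm=\sqrt{\frac{\sigma_2+s}{\sigma_3+s}}\cos\theta\pm\sqrt{\frac{\sigma_2-s}{\sigma_3-s}}\sin\theta,$$
$$g(\tau)=\frac1{\sigma_3+\tau}+\frac{\sigma_3-\sigma_1}{2\sigma_1(\sigma_2+\tau)(\sigma_3+\tau)}\max_{0\le s\le\tau}\big(\sigma_3u_+^2+\sigma_1u_-^2\big).$$

**Theorem 2.** *If $N=3$ and all $m_i>0$, then*
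$$k_-(\sigma,m)=\max_{\sigma_1\le\tau<\sigma_2}\left\{\Big(m_1g(\tau)+\frac{m_2}{\sigma_2+\tau}+\frac{m_3}{\sigma_3+\tau}\Big)^{-1}-\tau\right\}.$$

The choice $\tau=\sigma_1$ gives the Hashin–Shtrikman bound. As $\sigma_3\to\infty$, $g\to1/(2\sigma_1)$, and one recovers the formula of [6, 7].

### Method and conventions

Section 3 truncates an arbitrary field at successive levels of its smaller eigenvalue. Section 4 shows that $\Phi$ has bilinear supporting functions on the regions this truncation requires. Section 5 combines the two, and Section 6 proves Theorem 2.

The multipliers $\gamma$ are used as by Kohn and Strang [11]. The truncation was suggested by the contact sets in [13] and by Šverák's quasiconvex functions of Hessians [17]. Its proof borrows the idea of decomposing into rays from optimal transport [5]. The argument is two-dimensional, and we make no claim about dimension three.

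We use the following standard facts [3, 15]. The set $\{(A,m):A\in\mathcal G(m)\}$ is closed, invariant under rotations, and stable under further homogenization, in particular under lamination. If $\sigma$ has effective tensor $A$, then $1/\sigma$ has effective tensor $A/\det A$ (planar duality).

A *bilinear* function is a linear combination of $1,x,y,xy$. Integrals and areas of periodic objects are taken over one period.

## 2. The envelope

If $k$ is the harmonic mean of $k',k''$ with weights $\lambda,1-\lambda$, then
$$kx^2=\min\{\lambda k'x'^2+(1-\lambda)k''x''^2:\ \lambda x'+(1-\lambda)x''=x\}.\tag{1}$$

**Lemma 3.** *We have $\Phi(x,y)=\min_{\mathcal L}(k_1x^2+k_2y^2+\gamma\cdot m)$. The function $\Phi$ is symmetric, even in each variable and of class $C^{1,1}$, with $D^2\Phi\le2\sigma_NI$.*

*Proof.* The minimum is at most $W$ and is separately convex by (1), so it is at most $\Phi$. Conversely, consider the triples with $k_1x^2+k_2y^2+\gamma\cdot m\ge\Phi$ everywhere. They form a closed set that contains the pure phases and, by (1), is stable under both laminations. This set therefore contains $\mathcal L$.

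The symmetries are inherited from $W$. The formula shows that $\Phi-\sigma_N(x^2+y^2)$ is concave. A distributional Hessian that is bounded above and has nonnegative diagonal is bounded. ∎

## 3. A Lipschitz truncation theorem

Let $V:\mathbb R^2\to\mathbb R^2$ be smooth, with periodic gradient $G$ of mean $\bar G\ne0$. Let $s_1\ge|s_2|$ be the signed singular values of $G$. Thus $s_1=\|G\|$ is the operator norm and $s_1s_2=\det G$. For a closed periodic set $K$ and $\kappa=\pm1$ put
$$H_\kappa(L,K)=\int_{K^c}(s_1-L)\Big(1-\frac{\kappa s_2}L\Big).$$

**Theorem 4.** *Let $L_0>\dots>L_n\ge\|\bar G\|$, with $L_0>\max s_1$, and let $\delta>0$. There are closed periodic sets $\mathbb R^2=K_0\supset\dots\supset K_n$ such that $V|_{K_j}$ is $L_j$-Lipschitz, $s_1<L_j$ on $K_j$, and*
$$H_\kappa(L_{j+1},K_{j+1})\ge H_\kappa(L_j,K_j)-\delta\qquad(\kappa=\pm1).$$

A single level of this theorem implies the quasiconvexity of the Burkholder–Šverák function, recently proved in [1] by another method. Our application needs the monotonicity between levels, for both signs at once. We do not use [1].

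**Extensions.** Suppose $V|_K$ is $L$-Lipschitz and $L\ge\|\bar G\|$. Then $V|_K$ has an $L$-Lipschitz extension $f$ with $f(z)-\bar Gz$ periodic. To obtain it, take a Kirszbraun extension $f_0$, average the extensions $f_0(z+l)-\bar Gl$ over $l$ in large boxes of $\mathbb Z^2$, and pass to a locally uniform limit. If $K$ is empty, take $f(z)=\bar Gz$.

Since $\nabla f=G$ a.e. on $K$ and the determinant is a null Lagrangian,
$$\int_{K^c}(L^2-\kappa\det G)=\int_{K^c}(L^2-\kappa\det\nabla f)\ge0.\tag{2}$$
If $L=\|\bar G\|$ and $s_1<L$ on $K$, then $|K|=0$, because $\|\bar G\|\le\int\|\nabla f\|$.

Theorem 4 follows from an infinitesimal statement.

**Lemma 5.** *Let $L>\|\bar G\|$, and let $K$ be closed and periodic. Suppose that $V|_K$ is $L$-Lipschitz and $s_1<L$ on $K$. For small $\varepsilon>0$ there are relatively open periodic sets $R_\varepsilon\subset K$ such that $V$ is $(L-\varepsilon)$-Lipschitz on $K\setminus R_\varepsilon$, $|R_\varepsilon|=O(\varepsilon)$, and*
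$$\limsup_{\varepsilon\to0}\frac1\varepsilon\int_{R_\varepsilon}(L-s_1)\Big(1-\frac{\kappa s_2}L\Big)\le\int_{K^c}\Big(1-\frac{\kappa\det G}{L^2}\Big)\qquad(\kappa=\pm1).$$

*Proof.* By scaling take $L=1$. Fix an extension $f$ as above.

**Step 1: the set to be removed.** Call distinct points $p,q\in K$ *partners* if $|V(p)-V(q)|=|p-q|$. Then $f$ is an affine isometry on $[p,q]$. Write
$$\ell=|q-p|,\qquad e=\frac{q-p}\ell,\qquad e'=\frac{V(q)-V(p)}\ell,$$
$$\xi(p,q)=e-G(p)^Te',\qquad w(p,q)=\frac{\ell}{2|\xi(p,q)|}.$$
Since $\max_Ks_1<1$, the number $\xi\cdot e$ has a positive lower bound.

Put $p\in K$ in $R_\varepsilon$ if there is $q\in K$, called a *witness*, such that
$$|V(p)-V(q)|>(1-\varepsilon)|p-q|,\qquad \big|V(p)-f(\tfrac{p+q}2)\big|>(1-\varepsilon)\tfrac{|p-q|}2 .$$
This set is relatively open. If the first inequality holds, the triangle inequality puts $p$ or $q$ in $R_\varepsilon$. So $V$ is $(1-\varepsilon)$-Lipschitz on $K\setminus R_\varepsilon$.

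Because $\max_Ks_1<1$ and $\|\bar G\|<1$, there are $0<r<D$ such that $r\le|p-q|\le D$ for all partners and, for small $\varepsilon$, all witnesses. Hence the set of partner pairs is compact modulo $\mathbb Z^2$. Every limit of witness pairs as $\varepsilon\to0$ is a partner pair.

For any point $o$, the function $h_o(z)=|V(z)-f(o)|-|z-o|$ is nonpositive on $K$. Let $(p_0,q_0)$ be partners, with $\xi_0=\xi(p_0,q_0)$ and $\nu_0=\xi_0/|\xi_0|$. If $z$ is near $p_0$, and $o$ is near $q_0$ or $(p_0+q_0)/2$, then $\nabla h_o(z)$ is near $\xi_0$. Also $h_q(p)=0$ for a partner $q$, and $h_{(p+q)/2}(p)>-\varepsilon|p-q|/2$ for a witness $q$.

Consequently, given $w'>w(p_0,q_0)$, there are discs $B\ni p_0$ and $B'\ni q_0$ such that for $p\in B$:

* **(A)** if $p$ has a witness in $B'$, then $p+t\nu_0\notin K\cap B$ for $t\ge w'\varepsilon$;
* **(B)** if $p$ has a partner in $B'$, then $p+t\nu_0\notin K\cap B$ for $t>0$.

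For $B$ and $\varepsilon$ small, finitely many such discs $B'$ contain all partners and witnesses of points of $B$. By (A) and Fubini's theorem, the measures $\varepsilon^{-1}1_{R_\varepsilon}\,dz$ give mass at most $C\rho$ to discs of radius $\rho\le1$. In particular $|R_\varepsilon|=O(\varepsilon)$.

Let $\mu$ be any weak limit of these measures. It has no atoms and is carried by the set $Z$ of points that have a partner. With $\psi=(1-s_1)(1-\kappa s_2)$, it remains by (2) to prove
$$\int\psi\,d\mu\le\int_{K^c}(1-\kappa\det\nabla f).\tag{3}$$

**Step 2: the density of $\mu$.** For $p\in Z$ let $\mathcal N(p)$ be the set of unit vectors $\xi(p,q)/|\xi(p,q)|$, and let $w(p)=\max_qw(p,q)$, where $q$ runs over the partners of $p$. We split $Z$ into three Borel sets.

*(a) $\mathcal N(p)$ contains two independent vectors $\nu_1,\nu_2$.* Then $\nu_i\cdot(z-p)\le o(|z-p|)$ for $z\in K$. So for some rational vector $\nu$ and rational $\rho>0$, the point $p$ is the unique maximizer of $\nu\cdot z$ on $K\cap B(p,\rho)$. For fixed $\nu,\rho$, such points are $\rho$-separated. This set is therefore countable and $\mu$-null.

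In the other two cases, fix a point $p_0$ of that type, a vector $\nu_0\in\mathcal N(p_0)$ and a small disc $B$ about $p_0$. Let $\pi$ be the orthogonal projection along $\nu_0$.

*(b) $\mathcal N(p)$ consists of two opposite vectors.* By (A), each line parallel to $\nu_0$ meets $R_\varepsilon\cap B$ in length at most $C\varepsilon$. If the line contains a point of type (b) in $B$, then by (B) it meets $K\cap B$ only at that point. So if $F$ is a compact set of points of type (b) and $F\subset O\subset B$ with $O$ open, then
$$\mu(O)\le C|\pi(O)\setminus\pi(F)|.$$
Shrinking $O$ to $F$ gives $\mu(F)=0$. This set is also $\mu$-null.

*(c) $\mathcal N(p)$ is a single vector.* Call this set $Z_1$. Given $w'>w(p_0)$, for $B$ and $\varepsilon$ small, (A) shows that each line parallel to $\nu_0$ meets $R_\varepsilon\cap B$ in a set of diameter at most $w'\varepsilon$. Hence $\mu(F)\le w'|\pi(F)|\le w'\mathcal H^1(F)$ for compact $F\subset B$. Cover $Z_1\cap\{w<w'\}$ by countably many such discs, and let $w'$ vary. This gives
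$$\int\psi\,d\mu\le\int_{Z_1}\psi\,w\,d\mathcal H^1.\tag{4}$$

**Step 3: rays.** Only countably many affine isometries agree with $f$ on a nonempty open set. For each of them, the points of $K$ at which it agrees with $V$ are $r$-separated. All these points together form a countable set $E$.

A *ray* is a segment that joins two partners, is maximal among such segments, and has at least one end outside $E$.

Distinct rays have disjoint relative interiors. For collinear rays this follows from maximality. Suppose two rays with directions $e_1,e_2$ cross. The Lipschitz condition at the crossing gives $|e_1'\pm e_2'|\le|e_1\pm e_2|$, so $e_1'\cdot e_2'=e_1\cdot e_2$. Thus $f$ agrees with one isometry on both rays, and hence on their convex hull. All four ends would then lie in $E$.

If $p\in Z_1\setminus E$ and $w(p,q)=w(p)$, then $[p,q]$ is a ray. Indeed, an extension beyond $q$ would increase $w$, and an extension beyond $p$ would put opposite vectors in $\mathcal N(p)$.

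Consider the rays $[p,q]$ whose ends are close to those of a given ray $[p_0,q_0]$. Label each by the coordinate $u$ at which it crosses the perpendicular bisector of $[p_0,q_0]$. The labels form a Borel set. Two such rays do not cross, so their slopes relative to $[p_0,q_0]$ differ by at most $C|\tilde u-u|$. Therefore
$$|(\tilde p-p)\cdot e_0^\perp|\le C|\tilde u-u|+o(1)|\tilde p-p|,$$
where $o(1)$ is small with the neighbourhood. From $h_q(\tilde p)\le0$ and $h_{\tilde q}(p)\le0$ we also get
$$\xi(p,q)\cdot(\tilde p-p)\le C|\tilde p-p|^2,\qquad \xi(\tilde p,\tilde q)\cdot(p-\tilde p)\le C|\tilde p-p|^2 .\tag{5}$$
Thus $|\xi_0\cdot(\tilde p-p)|\le o(1)|\tilde p-p|$. Since $\xi_0\cdot e_0>0$, these estimates show that $p$ is a Lipschitz function of $u$. The same holds for $q$.

We may therefore partition the rays, modulo $\mathbb Z^2$, into countably many families $[p(u),q(u)]$, $u\in\Sigma$, with $\Sigma$ Borel and $p,q$ Lipschitz on $\mathbb R$. By (5), $p'\perp\xi(p,q)$ and $q'\perp\xi(q,p)$ a.e. on $\Sigma$.

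**Step 4: the trapezoid rule.** For one family, put
$$X(u,t)=(1-t)p+tq,\qquad \tilde X(u,t)=(1-t)V(p)+tV(q),$$
so that $\tilde X=f\circ X$ on $\Sigma\times[0,1]$. The Jacobians $j=\det(X_t,X_u)$ and $\tilde j=\det(\tilde X_t,\tilde X_u)$ are affine in $t$.

Let $u\in\Sigma$ be a non-isolated point at which $p,q$ are differentiable. Then $j(u,\cdot)$ does not change sign in $(0,1)$, since otherwise neighbouring rays would cross this one. Also $|\tilde j|\le|j|$, since $f$ is 1-Lipschitz. So $\Delta=j-\kappa\tilde j$ is affine in $t$ and does not change sign. The area formula gives
$$\int_{X(\Sigma\times(0,1))}(1-\kappa\det\nabla f)=\int_\Sigma\int_0^1|\Delta|\,dt\,du=\int_\Sigma\frac{|\Delta(u,0)|+|\Delta(u,1)|}2\,du.\tag{6}$$

Let $O$ be the orthogonal matrix with $Oe=e'$ and $\det O=\kappa$, and put $M=I-O^TG(p)$. Then $M^Te=\xi$ and $\Delta(u,0)=\ell\det(e,Mp')$. Since $p'\perp\xi$,
$$|\Delta(u,0)|=\ell\,|p'|\,|\det M|/|\xi| .$$
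The inequality $\operatorname{tr}(O^TG)\le s_1+\kappa s_2$ gives
$$\det M=1-\operatorname{tr}(O^TG)+\kappa s_1s_2\ge\psi(p).$$
Hence $\frac12|\Delta(u,0)|\ge\psi(p)\,w(p,q)\,|p'|$, and likewise at the end $q$.

Sum (6) over the families. By the one-dimensional area formula and Step 3, the right sides add up to at least $\int_{Z_1}\psi w\,d\mathcal H^1$. The sets on the left are disjoint. They meet $K$ in a null set, because $\|\nabla f\|=1$ a.e. on them. Since $1-\kappa\det\nabla f\ge0$, inequality (4) now gives (3). ∎

*Proof of Theorem 4.* Fix $0<\eta<L_0-\max s_1$. Call $(L,K)$ *admissible* if $K$ is closed and periodic, $V|_K$ is $L$-Lipschitz and $s_1\le L-\eta$ on $K$. Put $\tilde H_\kappa=H_\kappa+2\eta|K^c|$.

If $(L,K)$ is admissible and $L>\|\bar G\|$, then so is $(L-\varepsilon,K_\varepsilon)$, where
$$K_\varepsilon=(K\setminus R_\varepsilon)\cap\{s_1\le L-\varepsilon-\eta\}.$$
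The change in $H_\kappa$ has three parts.

* On $K^c$ it is $\varepsilon\int_{K^c}(1-\kappa\det G/L^2)+O(\varepsilon^2)$.
* On $R_\varepsilon$ it is $-\int_{R_\varepsilon}(L-s_1)(1-\kappa s_2/L)+O(\varepsilon^2)$.
* On the rest of $K\setminus K_\varepsilon$ the new integrand is at least $-2\eta$, provided $\varepsilon<\eta$.

Lemma 5 therefore gives
$$\tilde H_\kappa(L-\varepsilon,K_\varepsilon)\ge\tilde H_\kappa(L,K)-o(\varepsilon).\tag{7}$$

Given an admissible $(L_j,K_j)$, consider the admissible pairs with $L_{j+1}\le L\le L_j$, $K\subset K_j$ and
$$\tilde H_\kappa(L,K)\ge\tilde H_\kappa(L_j,K_j)-\eta(L_j-L)\qquad(\kappa=\pm1).$$
Order them componentwise. A chain has the lower bound $(\inf L,\bigcap K)$ in this family: a countable subchain has the same infimum and intersection, and dominated convergence applies. By Zorn's lemma there is a minimal pair. By (7) it has $L=L_{j+1}$, and we call its set $K_{j+1}$. The loss in $H_\kappa$ is at most $\eta(L_0+2)$, which is below $\delta$ for small $\eta$. ∎

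We will use the theorem in the following form.

**Corollary 6.** *Let $U:\mathbb R^2\to\mathbb R^2$ be smooth, with periodic gradient. Suppose the mean of $\nabla U$ is symmetric, with eigenvalues $\bar x\ge\bar y$. Let $x(z)\ge y(z)$ be the eigenvalues of the symmetric part of $\nabla U(z)$. Let $\alpha_0<\dots<\alpha_n=\bar y$, with $\alpha_0<\min y$.*

*Then there are measurable functions $0=\rho_0\le\rho_1\le\dots\le\rho_n=1$ on $\mathbb T$ such that $\rho_j=1$ on $\{y<\alpha_j\}$, $\int\rho_j(x+y-2\alpha_j)\ge0$, and the sequences*
$$I_j=\int\rho_j(y-\alpha_j),\qquad J_j=\int\rho_j(x-\alpha_j)(y-\alpha_j)$$
*are nonincreasing.*

*Proof.* For large $R$, apply Theorem 4 to $V(z)=Rz-U(z)$, with $L_j=R-\alpha_j$ and $\delta=R^{-2}$. Here $L_n=\|\bar G\|$, so $|K_n|=0$. We have $s_1=R-y+O(1/R)$ and $s_2=R-x+O(1/R)$ uniformly.

Let $\rho_j$ be weak-$*$ limits of $1_{K_j^c}$ along a sequence $R\to\infty$. Then $H_{-1}(L_j,K_j)\to-2I_j$ and $R\,H_{1}(L_j,K_j)\to-J_j$. The condition $s_1<L_j$ on $K_j$ gives $\rho_j=1$ on $\{y<\alpha_j\}$. Dividing (2) by $R$, with $\kappa=1$, gives the remaining inequality. ∎

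## 4. Bilinear supports on quadrants

Let $\mathcal Q_\alpha=[\alpha,\infty)^2$. For $P=(\beta,\alpha)$ and $t\in\mathbb R$ define
$$T_{P,t}(x,y)=\Phi(P)+\Phi_x(P)(x-\beta)+\Phi_y(P)(y-\alpha)-t(x-\beta)(y-\alpha).$$

**Proposition 7.** *If $\beta\ge\alpha>0$, there is $t$ such that $T_{P,t}\le\Phi$ on $\mathcal Q_\alpha$.*

We first treat the points where $\Phi=W$. This is where the isotropy of the phases is essential.

**Lemma 8.** *Let $\beta\ge\alpha\ge0$, $\beta>0$ and $\Phi(P)=W_i(P)$. Put $\tau=\sigma_i\alpha/\beta$. Then $T=T_{P,2\tau}\le\Phi$ on $\mathcal Q_\alpha$.*

*Proof.* Since $\Phi\le W_i$, we have $\nabla\Phi(P)=2\sigma_iP$. Hence
$$T(x,y)-T(y,x)=2(\sigma_i-\tau)(\beta-\alpha)(x-y).$$
By convexity, $T\le\Phi$ on the line $y=\alpha$. By this identity and the symmetry of $\Phi$, $T\le\Phi$ on all of $\partial\mathcal Q_\alpha$.

Each $W_l-T$ is coercive on $\mathcal Q_\alpha$. Suppose it has a negative minimum there. The minimum is at an interior point $P+(X,Y)$ with $Y>0$. The first and second order conditions give $\sigma_l\ge\tau$ and
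$$\sigma_lX+\tau Y=(\sigma_i-\sigma_l)\beta,\qquad \tau X+\sigma_lY=(\sigma_i-\sigma_l)\alpha .$$
Therefore
$$(\sigma_l^2-\tau^2)Y=-\alpha(\sigma_l-\sigma_i)^2 .$$
This forces $\sigma_l=\tau$, hence $\alpha>0$ and $l=i$. But $W_i-T$ is convex and vanishes to first order at $P$, so it is nonnegative. This contradiction shows that $T\le W$ on $\mathcal Q_\alpha$.

Consider the function equal to $\max(T,\Phi)$ on $\mathcal Q_\alpha$ and to $\Phi$ elsewhere. It is at most $W$. On each coordinate line it is either $\Phi$, or $\Phi$ with one arc replaced by its chord, so it is separately convex. By maximality it equals $\Phi$. ∎

*Proof of Proposition 7.* We may assume $\Phi(P)<W(P)$. We propagate Lemma 8 along paths in a grid.

**Step 1: discretization.** Let $\Phi_h$ be the largest function below $W$ on the grid $h(\mathbb Z+\frac12)^2$ whose horizontal and vertical second differences are nonnegative. It is even in each variable. At a node where $\Phi_h<W$, one of the two second differences vanishes, since otherwise the value could be raised.

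Extend $\Phi_h$ by bilinear interpolation. The extension is separately convex and at most $W+\sigma_Nh^2/2$. Hence, at the nodes,
$$\Phi\le\Phi_h\le\Phi+\sigma_Nh^2/2.\tag{8}$$

For a cell $C$, let $B_C$ be the bilinear function equal to $\Phi_h$ on $C$, and let $-t_C$ be its $xy$ coefficient. By separate convexity, $B_C\le\Phi_h$ on the horizontal and vertical strips containing $C$. By (8) and $\Phi\in C^{1,1}$, the numbers $t_C$ are uniformly bounded. For the same reason, if cells shrink to a point $P'$ and $t_C\to t'$, then $B_C\to T_{P',t'}$.

Choose cells $C_0\ni P$ and a sequence $h\to0$ along which $t_{C_0}\to t$. Fix $Q=(x_Q,y_Q)$ in the interior of $\mathcal Q_\alpha$ with $x_Q\ne\beta$. By continuity it suffices to show $T_{P,t}(Q)\le\Phi(Q)$. Put $\varsigma=\operatorname{sign}(x_Q-\beta)$.

**Step 2: a path of cells.** Given $C_j$, let $v_j=(x_j,y_j)$ be its lower vertex on the side $\varsigma$. Stop if

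1. $C_j$ meets the line $x=x_Q$, or
2. $C_j$ meets the line $y=0$, or
3. $\Phi_h(v_j)=W(v_j)$.

Otherwise a second difference vanishes at $v_j$. If the horizontal one vanishes, let $C_{j+1}$ be the adjacent cell on the side $\varsigma$. If not, let it be the cell below. The path stops at some cell $C_n$.

Write $B_j=B_{C_j}$ and $t_j=t_{C_j}$. After either kind of move, $B_j$ and $B_{j+1}$ agree on both coordinate lines through $v_j$. Thus
$$B_j-B_{j+1}=(t_{j+1}-t_j)(x-x_j)(y-y_j).\tag{9}$$
At the vertex of $C_j$ opposite to $v_j$ we have $B_{j+1}\le\Phi_h=B_j$. Hence
$$\varsigma(t_j-t_{j+1})\ge0,\qquad B_j(Q)\le B_{j+1}(Q).\tag{10}$$

In case 1, $B_n(Q)\le\Phi_h(Q)$ by the strip inequality. The same holds in case 2, because $B_n$ is then independent of $y$ and $\Phi_h$ is nondecreasing in $|y|$. If either case occurs along a subsequence, (10) finishes the proof.

**Step 3: the path ends at a contact point.** In case 3, pass to a subsequence with $v_n\to P_*=(\beta_*,\alpha_*)$. Then $\Phi(P_*)=W(P_*)$, so $P_*\ne P$. Also $\beta_*\ge\alpha\ge\alpha_*\ge0$. Lemma 8 gives $t_*$ such that
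$$D:=\Phi-T_{P_*,t_*}\ge0\quad\text{on }\mathcal Q_{\alpha_*}.$$

For small $\rho>0$, choose indices $k$ and a further subsequence such that $v_k\to P_\rho$ with $|P_\rho-P_*|=\rho$, $t_k\to t_\rho$, and $t_n$ converges. Note that $P_\rho\in\mathcal Q_{\alpha_*}$. We claim that
$$d:=\varsigma(t_\rho-t_*)\ge0 .$$

Use the coordinates $X=-\varsigma(x-\beta_*)$ and $Y=y-\alpha_*$. Both are nonincreasing along the path, so $X_\rho,Y_\rho\ge0$. By (9), the bilinear function $T_{P_\rho,t_\rho}-T_{P_*,t_*}$ is the limit of
$$\varsigma(t_n-t_*)XY+\sum_{j=k}^{n-1}\varsigma(t_j-t_{j+1})(X-X_j)(Y-Y_j).$$
It has the same value and gradient as $D$ at $P_\rho$. The coefficients in the sum are nonnegative by (10), so
$$D(P_\rho)\le dX_\rho Y_\rho,\qquad D_X(P_\rho)\le dY_\rho,\qquad D_Y(P_\rho)\le dX_\rho .$$

Suppose $d<0$. Then $X_\rho Y_\rho=0$ and $D(P_\rho)=0$. If $X_\rho>0$, then $D_Y(P_\rho)<0$, so $D$ is negative just above $P_\rho$, which is impossible. If $Y_\rho>0$, then $\alpha>\alpha_*$ and $P_\rho$ is an interior minimum of $D$ in $\mathcal Q_{\alpha_*}$. This contradicts $D_X(P_\rho)<0$. The claim follows.

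By (10) and the claim,
$$T_{P,t}(Q)\le T_{P_\rho,t_\rho}(Q)\le T_{P_\rho,t_*}(Q).$$
As $\rho\to0$, the right side tends to $T_{P_*,t_*}(Q)\le\Phi(Q)$. ∎

## 5. Proof of Theorem 1

Put $\hat\Phi(x,y)=\Phi(x_+,y_+)-2\sigma_1xy$. This function is symmetric and $C^{1,1}$, with $\hat\Phi_{yy}\le2\sigma_N$.

**Lemma 9.** *For all real $\beta\ge\alpha$ there is a function*
$$B(x,y)=c+\lambda(x+y)-b(y-\alpha)-t(x-\alpha)(y-\alpha),\qquad b,t\ge0,$$
*with $B\le\hat\Phi$ on $\mathcal Q_\alpha$ and with the same value and gradient as $\hat\Phi$ at $(\beta,\alpha)$.*

*Proof.* Every bilinear function has this form, apart from the signs. For $\alpha>0$, take the function from Proposition 7. For $\alpha\le0$, take the tangent line at $\beta$ to the convex function $x\mapsto\Phi(x_+,0)$; it lies below $\Phi(x_+,y_+)$ everywhere. In both cases subtract $2\sigma_1xy$.

For large $u$ we have $B(u,u)\le\hat\Phi(u,u)\le\gamma_1$, so $t\ge0$. If $\beta>\alpha$, then $B(\alpha,\beta)\le\hat\Phi(\alpha,\beta)=B(\beta,\alpha)$ gives $b\ge0$. If $\beta=\alpha$, the symmetry of the gradient gives $b=0$. ∎

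**The energy inequality.** Let $U$ be as in Corollary 6, with $\bar y\ge0$. Take equally spaced levels $\alpha_j$, with step $h=(\bar y-\alpha_0)/n$. Put $M_j=\int\rho_j$, and define $\beta_j\ge\alpha_j$ by
$$M_j(\beta_j+\alpha_j)=\int\rho_j(x+y).$$
If $M_j=0$, take $\beta_j=\alpha_j$. Note that $M_0=0$, $M_n=1$ and $\beta_n=\bar x$.

Fix $j$, and let $B$ be given by Lemma 9 at $(\beta_{j+1},\alpha_j)$. For each $l$, the function
$$B+b(y-\alpha_l)+t(x-\alpha_l)(y-\alpha_l)$$
is an affine function of $x+y$ and equals $B$ on the line $y=\alpha_l$. Hence
$$\int\rho_lB(x,y)=M_lB(\beta_l,\alpha_l)-bI_l-tJ_l .$$
Where $\rho_{j+1}>\rho_j$ we have $(x,y)\in\mathcal Q_{\alpha_j}$. Since $b,t\ge0$ and $I_l,J_l$ are nonincreasing,
$$\begin{aligned}\int(\rho_{j+1}-\rho_j)\hat\Phi(x,y)&\ge\int(\rho_{j+1}-\rho_j)B(x,y)\\&\ge M_{j+1}B(\beta_{j+1},\alpha_{j+1})-M_jB(\beta_j,\alpha_j)\\&\ge M_{j+1}\hat\Phi(\beta_{j+1},\alpha_{j+1})-M_j\hat\Phi(\beta_j,\alpha_j)-\sigma_Nh^2 .\end{aligned}$$
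The last line uses the tangency of $B$ and the bound on $\hat\Phi_{yy}$. Sum over $j$ and let $n\to\infty$. This gives
$$\int\hat\Phi(x,y)\ge\hat\Phi(\bar x,\bar y).$$

With $\omega=\frac12\operatorname{curl}U$, we have $|\nabla U|^2=x^2+y^2+2\omega^2$ and $\det\nabla U=xy+\omega^2$. So for every $i$,
$$\sigma_i|\nabla U|^2+\gamma_i-2\sigma_1\det\nabla U\ge\hat\Phi(x,y).$$
Since $\int\det\nabla U=\bar x\bar y$, every composite satisfies
$$\int\sigma|\nabla U|^2+\gamma\cdot m\ge\Phi(\bar x,\bar y).\tag{11}$$

**1 ⇒ 3.** In (11), take a positive semidefinite mean gradient that commutes with the effective tensor, and minimize over $U$. Smooth maps are dense, so this gives the first inequality of statement 3. Planar duality gives the second. Both pass to the closure.

**3 ⇒ 2.** The set $\mathcal L^+=\mathcal L+([0,\infty)^2\times\{0\})$ is closed. It is convex because harmonic means do not exceed arithmetic means. A linear functional bounded below on $\mathcal L^+$ has the form $k_1x^2+k_2y^2+\gamma\cdot m$, and its minimum is $\Phi(x,y)$ by Lemma 3.

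By separation, the first family of inequalities gives $(k^-,m)\in\mathcal L$ with $k^-\le(k_1,k_2)$ componentwise. The map $(k_1,k_2)\mapsto(1/k_2,1/k_1)$ takes the set $\mathcal L$ for $\sigma$ to the one for $1/\sigma$. So the second family gives $(k^+,m)\in\mathcal L$ with $k^+\ge(k_1,k_2)$.

Let $\sigma_h$ and $\sigma_a$ be the harmonic and arithmetic means of the phases with weights $m$. The slice of $\mathcal L$ at $m$ lies in $[\sigma_h,\sigma_a]^2$ and contains the simple laminates $(\sigma_h,\sigma_a)$ and $(\sigma_a,\sigma_h)$. It therefore has a point in each of the four closed quadrants centred at $(k_1,k_2)$. This remains true in the coordinates $(1/k_1,k_2)$, in which the slice is convex. Hence the slice contains $(k_1,k_2)$.

**2 ⇒ 1.** This follows from closedness and stability under lamination and rotation.

**Isotropic tensors.** Laminating $(k_1,k_2)$ with $(k_2,k_1)$ in a suitable proportion gives an isotropic conductivity at most $(k_1+k_2)/2$. So the least isotropic conductivity is
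$$k_-(\sigma,m)=\min\{\tfrac12(k_1+k_2):(k_1,k_2,m)\in\mathcal L\}.\tag{12}$$
This is convex and lower semicontinuous in $m$. Lemma 3 and convex duality give the stated formula. Planar duality gives the largest isotropic conductivity, and statement 3 gives all values in between. ∎

## 6. Proof of Theorem 2

Fix $\tau\in[\sigma_1,\sigma_2)$. Primes denote derivatives in $s\in[0,\tau]$.

### A family of bilinear functions

Put
$$a=\sqrt{(\sigma_2+s)(\sigma_3+s)}\cos\theta,\qquad b=\sqrt{(\sigma_2-s)(\sigma_3-s)}\sin\theta,$$
$$B_s(x,y)=2(a+b)x+2(a-b)y-2sxy-\frac{2a^2}{\sigma_3+s}-\frac{2b^2}{\sigma_3-s}.$$
Take $\gamma_3=0$ and $\gamma_2=2(\sigma_3-\sigma_2)$. For $i=2,3$, the convex function $W_i-B_s$ then has minimum zero. It is attained at $P_i=(x_i,y_i)$, where
$$x_i=\frac a{\sigma_i+s}+\frac b{\sigma_i-s},\qquad y_i=\frac a{\sigma_i+s}-\frac b{\sigma_i-s}.$$
In particular $(x_3,y_3)=(u_+,u_-)$. For $i=1,2$, a point $(x,y)$ is critical for $W_i-B_s$ exactly when
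$$\sigma_i(x-x_3)+s(y-y_3)=(\sigma_3-\sigma_i)x_3,\qquad s(x-x_3)+\sigma_i(y-y_3)=(\sigma_3-\sigma_i)y_3.\tag{13}$$
These equations imply
$$(\sigma_i^2-s^2)(y-y_3)=(\sigma_3-\sigma_i)(\sigma_iy_3-sx_3).\tag{14}$$

Differentiating $a$ and $b$ gives $(a+b)'=y_3$ and $(a-b)'=x_2$. Also $\partial_sB_s(P_3)=0$, because the minimum of $W_3-B_s$ is constant. Hence
$$\partial_sB_s=-2(x-x_2)(y-y_3).\tag{15}$$
Put $d_x=x_2-x_3$ and $d_y=y_2-y_3$. Differentiating the equations for $P_2$ and $P_3$ gives
$$P_2'=\frac{d_y}{\sigma_2^2-s^2}(-\sigma_2,\,s),\qquad P_3'=\frac{d_x}{\sigma_3^2-s^2}(-s,\,\sigma_3).$$
So $X=d_x\sqrt{\sigma_3^2-s^2}$ and $Y=d_y\sqrt{\sigma_2^2-s^2}$ satisfy
$$X'=-\frac{\sigma_2\sqrt{\sigma_3^2-s^2}}{(\sigma_2^2-s^2)^{3/2}}\,Y,\qquad Y'=-\frac{\sigma_3\sqrt{\sigma_2^2-s^2}}{(\sigma_3^2-s^2)^{3/2}}\,X.\tag{16}$$

At $s=\tau$ we have $b=0$ and $d_x=d_y>0$. By (16), $X$ and $Y$ are positive and decreasing on $[0,\tau]$. Therefore the squares $\mathcal S_s=[y_3,x_2]^2$ grow as $s$ decreases. Also $x_3>0$ and $x_3\ge y_3$, so $b\ge0$. By (14) with $i=2$, $\sigma_2y_3>sx_3$.

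Thus $S=sx_3/y_3$ satisfies $s\le S<\sigma_2$. By (13), $d_x=(\sigma_3-\sigma_2)(\sigma_2x_3-sy_3)/(\sigma_2^2-s^2)$, which gives
$$\frac{sS'}S=1-\frac{(\sigma_3-\sigma_2)(\sigma_3+s^2/S)(\sigma_2S-s^2)}{(\sigma_2^2-s^2)(\sigma_3^2-s^2)}.$$
The fraction increases with $S$. At $S=\sigma_2$ it equals $(\sigma_3-\sigma_2)(\sigma_3+s^2/\sigma_2)/(\sigma_3^2-s^2)<1$. So $S$ increases strictly from $0$ to $\tau$.

There is therefore a unique $s_*\in(0,\sigma_1]$ with $S(s_*)=\sigma_1$, and it depends continuously on $\tau$. Since
$$(\sigma_3x_3^2+\sigma_1y_3^2)'=2y_3y_3'(\sigma_1-S),$$
the maximum in the definition of $g$ is attained at $s_*$. In particular $g(\sigma_1)=1/(2\sigma_1)$. Set
$$\gamma_1=\frac{\sigma_3-\sigma_1}{\sigma_1}\max_s\,(\sigma_3x_3^2+\sigma_1y_3^2).$$

### The lower bound

The minimum of $W_1-B_s$ on the line $y=y_3$ is
$$\gamma_1-\frac{\sigma_3-\sigma_1}{\sigma_1}(\sigma_3x_3^2+\sigma_1y_3^2)\ge0 .$$
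At $s=s_*$ it is zero and is attained at $P_1=(\sigma_3x_3/\sigma_1,\,y_3)$. By (13), $P_1$ is a critical point of the convex function $W_1-B_{s_*}$. Hence $B_{s_*}\le W$ everywhere.

For $s>s_*$, the function $W_1-B_s$ is coercive on $\mathcal Q_{y_3}$. It is nonnegative on the boundary, since $b\ge0$. An interior minimum would require $\sigma_1\ge s$ and $y>y_3$, which contradicts (14) because $S>\sigma_1$. Hence $B_s\le W$ on $\mathcal S_s$.

Define a symmetric function $\chi_s$ by $\chi_s=0$ on $\mathcal S_s$, and $\chi_s=(x-x_2)(y-y_3)$ at the other points with $x\ge y$. This is a translated form of the Burkholder–Šverák function. On each coordinate line it is continuous and piecewise affine with increasing slopes. So
$$\Psi=B_\tau+2\int_{s_*}^\tau\chi_s\,ds$$
is symmetric and separately convex.

By (15), at a point with $x\ge y$ we have $\Psi=B_s$, where either $s=s_*$ or the point lies in $\mathcal S_s$. Hence $\Psi\le W$, and so $\Psi\le\Phi$. On the diagonal $\chi_s\ge0$. Theorem 1 now gives
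$$2ku^2+\gamma\cdot m-B_\tau(u,u)\ge0$$
for every $u\ge0$ and every $kI\in\mathcal G(m)$. With $a=a(\tau)$, the left side equals
$$2(k+\tau)u^2-4au+2a^2\Sigma_\tau,\qquad\Sigma_\tau=m_1g(\tau)+\frac{m_2}{\sigma_2+\tau}+\frac{m_3}{\sigma_3+\tau}.\tag{17}$$
The choice $u=a/(k+\tau)$ gives $k\ge\Sigma_\tau^{-1}-\tau$.

### Attainment

Call $(P,n,E)$, with $P=(x,y)$, *realizable* if some $(k_1,k_2,n)\in\mathcal L$ has $k_1x^2+k_2y^2+\gamma\cdot n\le E$. Realizable triples form a closed set. By (1), a convex combination of two of them is realizable if their points share a coordinate.

Let $C(s)=(x_2,y_3)$ and $E(s)=B_s(C(s))$. By (13), $x_3<x_2<\sigma_3x_3/\sigma_1$. So $C(s_*)$ lies strictly between $P_3$ and $P_1$ on a horizontal line. A simple laminate of phases 1 and 3 therefore realizes $(C(s_*),n(s_*),E(s_*))$, with $n_1(s_*)>0$.

We now add thin layers of phases 2 and 3 alternately, in the two directions. Put
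$$\lambda_2=\frac{y_3'}{d_y}=-\frac{Y'}Y>0,\qquad\lambda_3=-\frac{x_2'}{d_x}=-\frac{X'}X>0,$$
and let $n$ solve $n'=\sum_{i=2,3}\lambda_i(e_i-n)$ on $[s_*,\tau]$. By (15) and $B_s(P_i)=W_i(P_i)$,
$$C'=\sum_{i=2,3}\lambda_i(P_i-C),\qquad E'=\sum_{i=2,3}\lambda_i\big(W_i(P_i)-E\big).$$

Given a realizable triple with point $(x,y)$, mix in the proportion $\lambda_2\,ds$ of phase 2 at $(x,y_2(s))$. Then mix in the proportion $\lambda_3\,ds$ of phase 3, at the point with first coordinate $x_3(s)$ and the current second coordinate. This is a consistent Euler scheme for a smooth system of which $(C,n,E)$ is the solution. By closedness, $(C(\tau),n^\tau,E(\tau))$ is realizable, where $n^\tau=n(\tau)$.

The corners of $\mathcal S_\tau$ are $P_2$, $P_3$, $C(\tau)$ and the mirror image of $C(\tau)$. At each corner the energy $B_\tau$ is realized. Bilinear interpolation therefore realizes $B_\tau(u,u)$ at each diagonal point of the square, with fractions
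$$m=\lambda^2e_2+(1-\lambda)^2e_3+2\lambda(1-\lambda)n^\tau,\qquad0\le\lambda\le1.\tag{18}$$
For these fractions, (17) is nonpositive for some $u$, with $k=(k_1+k_2)/2$. Thus $k\le\Sigma_\tau^{-1}-\tau$. By (12), the bound is attained.

It remains to cover all $m$. The vector $n^\tau$ is continuous in $\tau$, and
$$0<n_1^\tau=n_1(s_*)\frac{X(\tau)Y(\tau)}{X(s_*)Y(s_*)}\le\frac{Y(\tau)}{Y(\sigma_1)}.$$
As $\tau\to\sigma_2$, $Y(\tau)\to0$. Meanwhile $X\ge X(\tau)$ stays bounded away from zero, and by (16) so does $Y(\sigma_1)$. Hence $n_1^\tau\to0$.

Given $m$, put $\mu=m_1/n_1^\tau$ and
$$F(\tau,m)=2\sqrt{(m_2-\mu n_2^\tau)_+\,(m_3-\mu n_3^\tau)_+}-\mu .$$
If $F(\tau,m)=0$, then $m$ has the form (18). For $\tau$ near $\sigma_2$, $F$ is negative. So if $F(\sigma_1,m)\ge0$, some $\tau$ gives an attained bound.

If $F(\sigma_1,m)<0$, decrease $m_1$ until $F(\sigma_1,\cdot)$ vanishes. Since $F$ is homogeneous in $m$, the normalized fractions admit an isotropic composite with $1/(k+\sigma_1)=\Sigma_{\sigma_1}$. Use it as the core of a coated-disc assemblage whose coating is the omitted amount of phase 1. In such an assemblage, $1/(k+\sigma_1)$ is the volume average of the corresponding values for core and coating [10, 15]. So the bound with $\tau=\sigma_1$ is attained at $m$. ∎
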